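# A converse to the Sodin–Yuditskii theorem, and two conjectures on Cantor polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R$ be compact, with rationally independent harmonic measures. We prove that $E$ carries a regular measure with asymptotically almost periodic recurrence coefficients if and only if it is a Widom set with the Direct Cauchy Theorem. The same method disproves Mantica's almost periodicity conjecture for self-similar measures: it fails on the symmetric Cantor set for all but countably many contraction ratios. We also show that the Widom factors of the middle-third Cantor measure are unbounded, which disproves a conjecture of Krüger and Simon.

## 1. Introduction

A *Jacobi matrix* is a bounded operator on $\ell^2(\mathbb Z)$,
$$(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1},\qquad a_n\ge0,\ b_n\in\mathbb R .$$
Its shift $SJ$ has coefficients $(a_{n+1},b_{n+1})$. It is *almost periodic* if the norm closure $X$ of its shifts, the *hull*, is compact. Then $X$ is an abelian group on which $S$ is a minimal translation. We write $\mathbb E$ for the Haar average. The *density of states* $N$ is defined by $\int f\,dN=\mathbb E\langle\delta_0,f(J)\delta_0\rangle$. Its support is the spectrum of every element of $X$, and also the essential spectrum of every half-line restriction.

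The *gaps* $(e_j^-,e_j^+)$ of a compact set $E\subset\mathbb R$ are the bounded components of $\mathbb R\setminus E$. The *gap labels* of $J$ are $N_j=N((-\infty,e_j^-])$, taken over the gaps of its spectrum. A family of reals is *independent* if no nontrivial finite integer combination of them is an integer.

If $\operatorname{cap}E>0$, let $\omega_E$ be the equilibrium measure and $g$ the Green function with pole at infinity. The *harmonic measures* are $\omega_j=\omega_E((-\infty,e_j^-])$. We call $E$ a *Widom set* if it is regular for the Dirichlet problem and $\sum_j\sup_{(e_j^-,e_j^+)}g<\infty$. It satisfies the *Direct Cauchy Theorem* (DCT) if Cauchy's formula holds for all Smirnov-class functions on $\overline{\mathbb C}\setminus E$ that vanish at infinity and have integrable boundary values. We denote by $R(E)$ the set of Jacobi matrices with spectrum in $E$ that are reflectionless on $E$; see (2).

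A probability measure with essential support $E$ and recurrence coefficients $(a_n,b_n)_{n\ge1}$ has *Widom factors* $W_n=a_1\cdots a_n/(\operatorname{cap}E)^n$. It is *regular* if $W_n^{1/n}\to1$. Its coefficients are *asymptotically almost periodic* if they differ by $o(1)$ from those of an almost periodic matrix.

### Known results

On finite unions of intervals, Szegő-class measures have asymptotically almost periodic coefficients [Wi, PY]. Peherstorfer [Pe] showed that suitable blocks of coefficients converge along $(n_\nu)$ exactly when all $n_\nu\omega_j$ converge modulo 1. He expected this to extend to infinitely many gaps.

For Widom sets with DCT, every element of $R(E)$ is almost periodic and purely absolutely continuous [SY, Yu], and Szegő-class measures are asymptotic to such elements [PY, Ch].

The best known converse is due to Volberg and Yuditskii [VY]. They assume that the $\omega_j$ are independent, that $E$ is a Widom set, and that every element of $R(E)$ is purely absolutely continuous. They prove that almost periodicity then implies DCT, and they call the Widom hypothesis "probably technical". The related work [Al, DY, DLS] also assumes it.

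On sets of measure zero, almost periodicity holds for certain Julia sets [BGH]. Mantica [Ma] conjectured asymptotic almost periodicity for self-similar measures. Krüger and Simon conjectured it for the middle-third Cantor measure [KS, Conjecture 3.1]. They also conjectured that its Widom factors are bounded above and below [KS, Conjecture 3.2]. See [Al] for a survey, and [CSYZ, AZ] for Widom factors of Chebyshev polynomials and under Szegő conditions.

### New results

**Theorem 1.** *Let $J$ be almost periodic, with infinite spectrum $E$ and independent gap labels. Suppose that $J$ is reflectionless on $E$. Then $E$ is a Widom set with DCT, $N=\omega_E$, and the hull of $J$ is $R(E)$. In particular, $J$ has purely absolutely continuous spectrum.*

The reflectionless hypothesis is vacuous if $|E|=0$. It holds whenever the Lyapunov exponent vanishes almost everywhere on $E$. The Julia set examples show that independence cannot be dropped.

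**Corollary 2.** *Let $E\subset\mathbb R$ be any compact set of positive capacity with independent harmonic measures. The following are equivalent.*

- (a) *$E$ is a Widom set with DCT.*
- (b) *For some regular measure with essential support $E$, the sequence $(a_{n_\nu},b_{n_\nu})$ converges whenever $n_\nu\to\infty$ and every $n_\nu\omega_j$ converges modulo 1.*
- (c) *Some regular measure with essential support $E$ has asymptotically almost periodic coefficients.*
- (d) *Some almost periodic $J\in R(E)$ has spectrum $E$ and density of states $\omega_E$.*

A *portion* of $E$ is a nonempty intersection of $E$ with an interval whose endpoints are not in $E$.

**Theorem 3.** *If an infinite portion $K$ of the spectrum of an almost periodic Jacobi matrix has Lebesgue measure zero, then the labels of the gaps of $K$ are not independent.*

For $0<r<1/2$ let $C_r=\{\sum_{k\ge0}\theta_kr^k:\theta_k\in\{0,1\}\}$. The Cantor measure $\mu_r$ is the law of this sum for independent fair digits. Up to scaling, $r=1/3$ is the classical case.

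**Theorem 4.**

(a) *For every $r\in(0,1/2)$ there is $c>0$ such that the Widom factors of $\mu_r$ satisfy*
$$(W_0W_1\cdots W_{n-1})^{1/n}\ge c\,n^{(\log_2(1/r)-1)/2}\qquad(n\ge1).$$
*For $r=1/3$ the exponent is $0.292\ldots$, so Conjecture 3.2 of [KS] is false.*

(b) *For all but countably many $r\in(0,1/2)$, no almost periodic Jacobi matrix has density of states $\omega_{C_r}$. For these $r$, no regular measure with essential support $C_r$ has asymptotically almost periodic coefficients.*

Part (b) applies to $\mu_r$, to its versions with unequal digit probabilities, and to $\omega_{C_r}$. All of these are regular by the criteria in [ST, Chapter 4]. We do not decide whether $1/3$ belongs to the exceptional set in (b), so Conjecture 3.1 of [KS] itself remains open. By Theorem 3, it would force rational relations among the harmonic measures in every portion of $C_{1/3}$.

## 2. Preliminaries

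Let $J_+$ and $J_-$ be the restrictions of $J$ to $n\ge1$ and $n\le-1$. Let $\Pi$ be the projection onto $n\ge1$. Put
$$h_+(z)=a_0^2\langle\delta_1,(J_+-z)^{-1}\delta_1\rangle,\qquad h_-(z)=a_{-1}^2\langle\delta_{-1},(J_--z)^{-1}\delta_{-1}\rangle,$$
and write $h_\pm(z)=\int d\sigma_\pm(t)/(t-z)$. With $G(z)=\langle\delta_0,(J-z)^{-1}\delta_0\rangle$,
$$H:=-1/G=z-b_0+h_++h_-.\tag{1}$$
By the exponential Herglotz representation, $H$ is determined by $\xi(x)=\pi^{-1}\arg H(x+i0)$.

### Divisors

Suppose $\operatorname{spec}J\subset E$. Then $G$ is strictly increasing on each gap. So there is $x_j\in[e_j^-,e_j^+]$ with $\xi=0$ on $(e_j^-,x_j)$ and $\xi=1$ on $(x_j,e_j^+)$. Also $\xi=1$ to the left of $E$ and $\xi=0$ to the right.

An eigenvector of $J_\pm$ with eigenvalue in gap $j$ cannot extend by zero to an eigenvector of $J$. Hence such an eigenvalue is simple, is an atom of $\sigma_\pm$, and equals $x_j$. If $x_j$ is interior to the gap, it is an atom of exactly one of $\sigma_\pm$; otherwise two half-line eigenvectors would combine to an eigenvector of $J$. Let $\epsilon_j=\pm$ record which one.

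Regard $D_j(J)=(x_j,\epsilon_j)$ as a point of the circle $\mathbb T_j$ formed by gluing two copies of the closed gap at their endpoints. The *divisor* $D=(D_j)_j$ is continuous under coefficientwise convergence, because $G$ converges locally uniformly off $E$ and $\sigma_\pm$ converge weakly.

### Reflectionless matrices

The matrix $J$ is *reflectionless on $E$* if
$$\operatorname{Re}H(x+i0)=0,\qquad\operatorname{Im}h_+(x+i0)=\operatorname{Im}h_-(x+i0)\qquad\text{for a.e. }x\in E.\tag{2}$$
Assume $|E|>0$. We use four standard facts.

**(R1)** Boundary values of $H$ are nonzero a.e., so (2) gives $\operatorname{Im}h_\pm>0$ a.e. on $E$. Thus $h_\pm$ are not rational, and all $a_n>0$. Let $u^\pm$ solve $Ju=zu$ and be square summable at $\pm\infty$. For $m(u)=-a_0u_1/u_0$ we have $m(u^+)=h_+$ and $m(u^-)=h_+-H$. Condition (2) says that these have conjugate boundary values, so it is shift invariant. The block $M$ of $(J-z)^{-1}$ at the sites $0,1$ satisfies
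$$M^{-1}=\begin{pmatrix}h_+-H&a_0\\a_0&a_0^2/h_+\end{pmatrix}.\tag{3}$$
Hence $\operatorname{Im}M(x+i0)$ is positive definite a.e. on $E$.

**(R2)** $R(E)$ is closed under coefficientwise convergence. Indeed, (2) holds exactly when the Herglotz functions $H$ and $-1/(h_++c)-1/(H-h_+-c)$, $c=1,2$, have argument $\pi/2$ a.e. on $E$. Boundary arguments converge weak-$*$ when Herglotz functions converge to a nonzero limit.

**(R3)** Call $J\in R(E)$ *tame* if $\sigma_++\sigma_-$ has no singular part on $E$. A tame matrix is the only element of $R(E)$ with its divisor. Indeed, $\xi=1/2$ on $E$, so the divisor determines $H$. The absolutely continuous part of the measure of $H$ is split equally between $\sigma_\pm$, and the signs assign the atoms.

**(R4)** If $J\in R(E)$ and $D_j(J)=(\lambda,+)$ with $\lambda$ interior, move the atom at $\lambda$ from $\sigma_+$ to $\sigma_-$. This *flip* defines a matrix in $R(E)$ and changes only the sign $\epsilon_j$ in the divisor. Indeed, $H$ and (2) are unchanged. By (3), the diagonal entries $-1/H$ and $h_+(H-h_+)/(a_0^2H)$ of $M$ remain analytic off $E$.

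### The Lyapunov exponent

For almost periodic $J$ with $\mathbb E\log a_0>-\infty$, the Lyapunov exponent is
$$\gamma(z)=\int\log|z-t|\,dN(t)-\mathbb E\log a_0.$$
For $\operatorname{Im}z>0$, the integral equals $\mathbb E\log|z-b_0+h_+|$ by the Thouless formula. Average the logarithm of the imaginary part of $h_+(S^{-1}J)=-a_{-1}^2/(z-b_0+h_+)$, and do the same for $h_-$. This gives Kotani's identity
$$2\gamma(z)=\mathbb E\log\Big(1+\frac{\operatorname{Im}z}{\operatorname{Im}h_\pm(z)}\Big).\tag{4}$$
In particular $\gamma\ge0$. We recall Kotani's argument [S1], since we do not assume $\inf a_n>0$.

**Lemma 5.** *If $\gamma=0$ a.e. on $E=\operatorname{spec}J$, then $X\subset R(E)$.*

*Proof.* We may assume $|E|>0$. Let $z=x+iy$ and $n_\pm=\operatorname{Im}h_\pm+y/2$. Since $\log(1+s)\ge s/(1+s/2)$, (4) gives $\mathbb E(1/n_\pm)\le2\gamma/y$. Also $\mathbb E\operatorname{Im}G=\partial_y\gamma$. Therefore
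$$\mathbb E\Big[\Big(\frac1{n_+}+\frac1{n_-}\Big)\frac{(\operatorname{Re}H)^2+(n_+-n_-)^2}{|H|^2}\Big]\le4\Big(\frac\gamma y-\partial_y\gamma\Big).$$
For a.e. $x\in E$, $\gamma(x)=0$ and $\partial_y\gamma$ has a finite limit as $y\downarrow0$. The right side then tends to zero. Fatou's lemma and Fubini's theorem give (2) for almost every element of $X$, and (R2) gives it for all. ∎

## 3. Independent labels force all divisors to occur

Let $X$ be the hull of an almost periodic matrix with spectrum $E$. The first lemma refines the winding-number form of gap labelling [JM, DS] and allows vanishing $a_n$.

**Lemma 6.** *For each gap $j$ there is a continuous character $\chi_j:X\to\mathbb R/\mathbb Z$ with $\chi_j\circ S=\chi_j+N_j$ and the following properties.*

(i) *Under a suitable identification $\mathbb T_j=\mathbb R/\mathbb Z$, we have $D_j=\chi_j+v_j$ with $v_j:X\to\mathbb R$ continuous.*

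(ii) *Let $y$ in gap $j$ not be an eigenvalue of $J_+$, and let $Q=1_{(-\infty,y)}(J_+)$. Then $\sum_{i=1}^n(Q_{ii}-N_j)$ has a Cesàro limit. Modulo 1, this limit equals $\chi_j(J)$ plus a constant independent of $J$ and $y$.*

*Proof.* Let $P=1_{(-\infty,y)}(J)$ and
$$\tau_y(J)=\operatorname{tr}(Q-\Pi P\Pi).$$
The operator $Q-\Pi P\Pi$ is a contour integral of $(J_+-z)^{-1}-\Pi(J-z)^{-1}\Pi$, which has rank at most one. So it is trace class, and $\tau_y$ is continuous on the open set $\{D_j\ne(y,+)\}$.

For $y<y'$ in the gap, $\tau_{y'}-\tau_y$ equals 1 if $D_j$ lies on the arc $\{(x,+):y<x<y'\}$, and 0 otherwise. Thus the $\tau_y$ define a continuous map $\tau:X\to\mathbb R/\mathbb Z$. Suitable real branches of the angular coordinate on $\mathbb T_j$, cut at $(y,+)$ and at $(y',+)$, differ in exactly the same way. Hence $D_j-\tau$ has a continuous real lift on $X$.

A trace class difference of two projections has integer trace. Comparing the half-lines $n\ge1$ and $n\ge2$ therefore gives
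$$\tau(SJ)=\tau(J)+\varphi(J)\pmod1,\qquad\varphi=P_{11},\qquad\mathbb E\varphi=N_j.$$
Let $Y$ be the suspension of $X$, that is, $X\times\mathbb R$ with $(J,t+1)\sim(SJ,t)$. It is a compact connected abelian group. Extend $\tau$ to $Y$ by $\tau(J)+t\varphi(J)$ for $0\le t\le1$.

By the Bohr–van Kampen theorem [vK], a continuous map from such a group to $\mathbb R/\mathbb Z$ is the sum of a character $\chi$ and a continuous real function $u$. Comparing growth rates along the flow shows that $\chi(J,t)=\chi(J,0)+N_jt$. Restricting to $X$, we obtain
$$\tau=\chi_j+u\pmod1,\qquad\varphi-N_j=u\circ S-u.$$
The second identity holds in $\mathbb R$, by continuity in $t$. The first proves (i). Finally,
$$\sum_{i=1}^n(Q_{ii}-N_j)=\tau_y(J)+u(S^nJ)-u(J)+o(1),$$
and unique ergodicity gives (ii). ∎

**Lemma 7.** *If the labels $N_j$, $j\in F$, are independent, then $(D_j)_{j\in F}$ maps $X$ onto $\prod_{j\in F}\mathbb T_j$.*

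*Proof.* By compactness we may take $F$ finite. The $\chi_j$, $j\in F$, generate a copy of $\mathbb Z^F$ in the dual group $\widehat X$. Since $\mathbb R^F$ is divisible, the inclusion $\mathbb Z^F\subset\mathbb R^F$ extends to a homomorphism $\widehat X\to\mathbb R^F$. Its dual is a continuous map $s:\mathbb R^F\to X$ with $\chi_j(s(t))=t_j\bmod1$.

By Lemma 6(i), $(D_j\circ s)_j$ lifts to $t\mapsto t+(v_j(s(t)))_j$. This is a bounded continuous perturbation of the identity of $\mathbb R^F$. It is onto by Brouwer's fixed point theorem. ∎

**Proof of Theorem 3.** Suppose the labels are independent. Split $K$ at a gap into two portions $K'$ and $K''$, with $K'$ infinite. By Lemma 7, some $J\in X$ has $x_j$ interior in every gap of $K'$ and $x_j=e_j^+$ in every gap of $K''$.

Since $|K''|=0$, the function $\xi$ agrees a.e. near the convex hull of $K''$ with a $\{0,1\}$-valued step function. So $H$ is meromorphic there, and $\sigma_\pm$ have finite support near $K''$.

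If $a_n>0$ for all $n\ge0$, then $\delta_1$ is cyclic for $J_+$ and $\sigma_+$ is a positive multiple of its spectral measure. This contradicts $K''\subset\operatorname{spec}_{\rm ess}J_+$. Thus $a_n=0$ for some $n\ge0$, and likewise for some $n<0$. Hence $G$ is a nonzero rational function. But it vanishes in each of the infinitely many gaps of $K'$, a contradiction. ∎

## 4. Proofs of Theorem 1 and Corollary 2

Assume the hypotheses of Theorem 1. By Theorem 3, $|E|>0$. By (R1) and (R2), $X\subset R(E)$ and $\min_Xa_0>0$. Eigenvalues therefore have finite multiplicity. Since $E$ is the essential spectrum, it has no isolated points. By Theorem 3 again, every portion of $E$ has positive measure.

### Step 1. The hull is $R(E)$

By Lemma 7 and (R3), $X$ contains every tame matrix. It suffices to show that tame matrices are dense in $R(E)$. We combine a Darboux transformation [GT] with spectral averaging.

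Let $J\in R(E)$ and let $s$ be large and positive. Put $q_n=u^+_{n+1}(s)/u^+_n(s)$. Then $q_n=(a_n/s)(1+O(1/s))$ uniformly in $n$. The operator
$$(Au)_n=\sqrt{a_n/q_n}\,(u_{n+1}-q_nu_n)$$
is invertible and satisfies $A^*A=s-J$. So the Jacobi matrix $\widetilde J=s-AA^*$ has the same spectrum as $J$. Its coefficients are
$$\tilde a_n^2=a_na_{n+1}q_{n+1}/q_n,\qquad\tilde b_n=b_{n+1}+a_{n+1}q_{n+1}-a_nq_n.$$
Thus $\widetilde J\to SJ$ as $s\to\infty$.

The Weyl solutions of $\widetilde J$ are $Au^\pm$. Evaluating $A^*Au=(s-z)u$ at $n=1$ gives
$$\widetilde m(Au)=-\frac{a_0}{q_0}+(s-z)\Big(1+\frac c{m(u)-c}\Big),\qquad c=h_+(s)=-a_0q_0<0.$$
For $z\in E$ this is a real Möbius map, so $\widetilde J\in R(E)$. The formula also shows that, on $E$, the measures $\tilde\sigma_\pm$ are $|c|(s-t)$ times the Herglotz measures of $-1/(h_+-c)$ and $-1/(H-h_++c)$.

For a nonconstant Herglotz function $F$, the measures $\sigma^c$ of $-1/(F-c)$ satisfy $\int\sigma^c(B)\,dc=|B|$ (spectral averaging, see [SW]). The singular part of $\sigma^c$ is carried by $\{x:F(x+i0)=c\}$. For $F=h_+$ and $F=H-h_+$, the set $\{x\in E:F(x+i0)\in\mathbb R\}$ is null by (R1). So for a.e. $c$ these measures have no singular part on $E$.

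Since $h_+'(s)>0$, the matrix $\widetilde J$ is tame for a.e. large $s$. Hence $SJ\in X$, and $X=R(E)$.

### Step 2. The effect of a flip

If $E$ has no gaps it is an interval, and we may go to Step 4. Otherwise fix a gap $k$, a point $y$ in it, and $P=1_{(-\infty,y)}(J)$.

For $\lambda\in\mathbb C\setminus E$ let $v=v(\lambda,J)$ be the solution $u^+$ normalized by $\|\Pi v\|=1$. Up to a phase it is continuous in $(\lambda,J)$. This holds because $\Pi(J-\lambda)^{-1}\delta_0$ and $\Pi(J-\lambda)^{-1}\delta_{-1}$ are multiples of $\Pi v$ and are not both zero. Define
$$p(\lambda)=\mathbb E\|P\Pi v\|^2\in[0,1].$$

**Claim 1.** *If $J'$ is obtained from $J$ by a flip at $\lambda$, then $\chi_k(J')-\chi_k(J)=p(\lambda)\pmod1$.*

Move $y$ within its gap, if necessary, to avoid the spectrum of $J_+$. Let $u$ be the eigenvector of $J_+$ at $\lambda$. Removing the atom identifies $J'_+$ with the restriction of $J_+$ to $u^\perp$.

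The first $n$ basis vectors for $J'_+$ span the polynomials of degree less than $n$ in its spectral representation. Under our identification, they therefore span the projection of $\ell^2(\{1,\dots,n\})$ onto $u^\perp$. This space is
$$\big(\ell^2(\{1,\dots,n\})\oplus\mathbb Cu^{(n)}\big)\ominus\mathbb Cu,$$
where $u^{(n)}$ is the normalized restriction of $u$ to $\{i>n\}$. Let $Q,Q'$ be as in Lemma 6(ii). Taking the trace of $Q$ over this space gives
$$\sum_{i=1}^n(Q'_{ii}-Q_{ii})=\langle u^{(n)},Qu^{(n)}\rangle-1_{\lambda<y}.$$
Since $Q-\Pi P\Pi$ is compact, we may replace $Q$ by $P$ on the right with error $o(1)$. Moreover, $\langle u^{(n)},Pu^{(n)}\rangle$ is the value of $\|P\Pi v\|^2$ at $S^nJ$. Unique ergodicity and Lemma 6(ii) prove the claim.

**Claim 2.** *There is $c>0$ such that $\min(p(\lambda),1-p(\lambda))\ge c\,g(\lambda)$ for every $\lambda$ in every gap.*

The set $E\cap(-\infty,y)$ has positive measure. By the positivity of $\operatorname{Im}M$ in (R1), the Gram matrix of $P\delta_0,P\delta_1$ is positive definite. By compactness this holds uniformly on $X$. Now
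$$(J-\lambda)\Pi v=a_0(v_1\delta_0-v_0\delta_1).$$
Apply $P$ and use $\|J-\lambda\|\le\operatorname{diam}E$. This gives $\|P\Pi v\|^2\ge c|v_0|^2$. The same argument applies to $1-P$.

For $\operatorname{Im}\lambda>0$ we have $\operatorname{Im}h_+/\operatorname{Im}\lambda=\|\Pi v\|^2/|v_0|^2$. By (4) and continuity, for $\lambda$ in a gap,
$$2\gamma(\lambda)=\mathbb E\log(1+|v_0|^2)\le\mathbb E|v_0|^2.$$
Finally $\gamma\ge g$ off $E$ by the maximum principle, since $\gamma$ is nonnegative and harmonic there with the same pole as $g$. This proves the claim.

### Step 3. $E$ is a Widom set

Fix a tame $J^0$ and any points $\lambda_j$ in the gaps. For a finite set $F\subset\{j>n\}$, Lemma 7 gives $J_F\in X$ with divisor $(\lambda_j,+)$ for $j\in F$ and $D_j(J^0)$ otherwise. Let $J_F'$ be the result of flipping all the signs in $F$.

As $n\to\infty$, both divisors tend to $D(J^0)$ uniformly in $F$. By compactness and (R3), both matrices tend to $J^0$ uniformly in $F$. By Claim 1, for large $n$ every sum $\sum_{j\in F}p(\lambda_j)$ is then within $1/10$ of an integer.

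Represent each $p(\lambda_j)$, $j>n$, modulo 1 in $[-1/10,1/10]$. By induction on $|F|$, all finite sums of these representatives lie in that interval. So they are absolutely summable, and Claim 2 gives $\sum_jg(\lambda_j)<\infty$. The $\lambda_j$ were arbitrary, so
$$\sum_j\sup_{(e_j^-,e_j^+)}g<\infty.\tag{5}$$

It remains to check Dirichlet regularity. Extend $g$ subharmonically to $\mathbb C$, and suppose $g(x)>0$ for some $x\in E$. The set $E$ accumulates at $x$ from at least one side. A segment with a polar set removed is not thin at its endpoint, and $g=0$ on $E$ outside a polar set. So $g>g(x)/2$ at gap points approaching $x$ from that side. These points lie in infinitely many gaps, contradicting (5).

### Step 4. DCT holds

Let $\Gamma^*$ be the character group of the fundamental group of $\overline{\mathbb C}\setminus E$. It is a product of circles indexed by the gaps. Put $\beta=(e^{2\pi i\omega_j})_j\in\Gamma^*$. Let $k(\alpha)$ be the supremum of $|f(\infty)|^2$ over the unit ball of the character-automorphic Hardy space $H^2(\alpha)$. By normal families, $k$ is upper semicontinuous.

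We use three published facts about arbitrary Widom sets.

- $k$ is bounded above and below by positive constants [VY, §2].
- For each $\alpha$ there is $J(\alpha)\in R(E)$ with $(a_1\cdots a_n)^2/(\operatorname{cap}E)^{2n}=k(\alpha\beta^n)/k(\alpha)$ for all $n\ge1$ [VY, §2].
- DCT holds if and only if $k$ is continuous. This is due to Hayashi and Hasumi [Ha]; see also [BLY].

By Step 1, every $J(\alpha)$ belongs to $X$. So the continuous function $2\log(a_1/\operatorname{cap}E)$ has bounded Birkhoff sums along an orbit. By the Gottschalk–Hedlund theorem it equals $\psi\circ S-\psi$ with $\psi\in C(X)$.

In particular $\mathbb E\log a_0=\log\operatorname{cap}E$. The nonnegative harmonic function $\gamma-g$ therefore vanishes at infinity. Hence $\gamma=g$ and $N=\omega_E$. The $\omega_j$ are thus independent, and $\{\beta^n:n\ge1\}$ is dense in $\Gamma^*$.

For $\varepsilon>0$ let
$$V=\{\alpha':\ k(\alpha\alpha')\ge e^{-\varepsilon}k(\alpha)\text{ and }k(\alpha/\alpha')\ge e^{-\varepsilon}k(\alpha)\text{ for all }\alpha\}.$$
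This set is closed by upper semicontinuity. It contains $\beta^n$ whenever $\|\psi\circ S^n-\psi\|_\infty\le\varepsilon$, and such $n$ occur with bounded gaps. So finitely many translates of $V$ cover $\Gamma^*$, and $V$ has interior.

Then $VV^{-1}$ is a neighbourhood of the identity, and translation by its elements changes $\log k$ by at most $2\varepsilon$. Hence $k$ is continuous and DCT holds. Absolute continuity follows from DCT [Yu, VY]. This proves Theorem 1. ∎

### Proof of Corollary 2

(a)⇒(b). Take the spectral measure of $J(\alpha)_+$. It is regular by the bounds on $k$. By [SY], its coefficients are continuous functions of $\alpha\beta^n$.

(b)⇒(c). The limits in (b) define a function $f$ on $\Gamma^*$. It is well defined by interleaving sequences, and continuous by a diagonal argument. Compactness gives $(a_n,b_n)-f(\beta^n)\to0$.

(c)⇒(d). Let $J$ be the almost periodic limit. It has spectrum $E$ by Weyl's theorem. Its density of states is the limiting zero distribution of the orthogonal polynomials, which is $\omega_E$ by regularity [S2, Theorem 1.7]. Regularity also gives $\mathbb E\log(a_0+\varepsilon)\ge\log\operatorname{cap}E$ for every $\varepsilon>0$. Letting $\varepsilon\downarrow0$ yields $0\le\gamma\le g$, so Lemma 5 applies.

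(d)⇒(a). This is Theorem 1. ∎

## 5. Energy on Cantor sets and Theorem 4(a)

Identify $C_r$ with $\Sigma=\{0,1\}^{\mathbb N_0}$, so that $\mu_r$ becomes the fair-coin measure $m$. Write $[w]$ for the cylinder of a word $w$, $\omega_r$ for the equilibrium measure, and $L=\log(1/r)$.

If $\{\theta,\theta'\}=\{w1\xi,w0\xi'\}$, the logarithmic kernel $-\log|x-x'|$ equals $L|w|+\eta_r(\theta,\theta')$, where
$$\eta_r(\theta,\theta')=-\log\Big(1+\sum_{k\ge1}(\xi_k-\xi_k')r^k\Big).$$

Let $\mathcal H$ be the Hilbert space of finitely additive set functions on cylinders with $\|\nu\|^2=\sum_{w\ne\emptyset}|\nu[w]|^2<\infty$. Its subspace $\mathcal H_0$ of total mass zero is $m^\perp$. The measures $fm$ with $f$ locally constant are dense in $\mathcal H$: redistribute $\nu$ uniformly within the cylinders of a large depth. For measures of finite energy, the mutual logarithmic energy is
$$I(\nu,\nu')=L\langle\nu,\nu'\rangle+B_r(\nu,\nu'),\qquad B_r(\nu,\nu')=\iint\eta_r\,d\nu\,d\nu'.\tag{6}$$
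We abbreviate $I(\nu)=I(\nu,\nu)$.

**Lemma 8.** *$B_r$ extends to a bounded bilinear form on $\mathcal H$, holomorphic in $|r|<1/2$. For $0<r<1/2$, we have $I(\nu)\ge c_r\|\nu\|^2$ for real $\nu\in\mathcal H_0$, with $c_r>0$.*

*Proof.* Let $|r|\le r_0<1/2$. Truncate the series in $\eta_r$ and telescope. The $l$-th term depends only on the first $l$ digits of $\xi,\xi'$ and is $O(r_0^l)$. By Cauchy–Schwarz,
$$\sum_w\Big(\sum_{|u|=l}|\nu[w1u]|\Big)\Big(\sum_{|u|=l}|\nu'[w0u]|\Big)\le2^l\|\nu\|\|\nu'\|.$$
So the $l$-th form has norm $O((2r_0)^l)$, which proves the first assertion.

For $\nu=fm$ of mass zero, with $f$ real and locally constant,
$$I(\nu)=\iint_{x<y}\frac{\nu([x,y])^2}{(y-x)^2}\,dx\,dy.$$
This follows from $\int_0^R(t-|s|)_+t^{-2}dt=\log(R/|s|)-1+|s|/R$ as $R\to\infty$. Each cylinder $[w]$ is flanked by complementary intervals of length at least $cr^{|w|}$. So the pairs with $[x,y]\cap C_r=[w]$ contribute at least $c_r\nu[w]^2$. Sum over $w$ and use density. ∎

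We also need the standard estimate
$$\omega_r[wi]\ge c\,\omega_r[w]\qquad(i=0,1),\tag{7}$$
with $c=c(r)>0$. To see it, surround $[w]$ by two concentric discs $U'\Subset U$ that meet $C_r$ only in $[w]$. Choose them so that the configurations for all $w$ are similar. The harmonic measure of $[wi]$ in $\overline{\mathbb C}\setminus C_r$ dominates its harmonic measure in $U\setminus[w]$. By scale invariance it is at least $c$ on $\partial U'$. The maximum principle outside $U'$ gives (7).

**Proof of Theorem 4(a).** Constants below depend only on $r$. Fix $n\ge2$ and write $\omega=\omega_r$. Let $\mathcal P$ be the partition into maximal cylinders with $\omega[w]\le1/n$. By (7), $|\mathcal P|\le Cn$ and $\omega[wu]\le(1-c)^{|u|}\omega[w]$.

Let $\rho$ be the probability measure with $m$-density $2^{|w|}\omega[w]$ on each $[w]\in\mathcal P$. The potential of $\omega$ is constant quasi-everywhere on $C_r$. Hence, by Lemma 8,
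$$I(\rho)-I(\omega)=I(\rho-\omega)\le C\sum_{w\in\mathcal P}\sum_u\big(\rho[wu]^2+\omega[wu]^2\big)\le C/n.\tag{8}$$
Put $\ell=\sum_{w\in\mathcal P}|w|\,\omega[w]$. By Jensen's inequality, $\sum_{\mathcal P}\omega[w]\log(2^{|w|}\omega[w])\ge0$. Thus $\ell\ge\log_2n$.

Cut the line into $n$ consecutive intervals of $\rho$-mass $1/n$. Let $\rho_1,\dots,\rho_n$ be the normalized restrictions of $\rho$ to them. Heine's formula states that
$$(\operatorname{cap}C_r)^{n(n-1)}\prod_{k<n}W_k^2=\frac1{n!}\int\prod_{i\ne j}|x_i-x_j|\,d\mu_r^{\otimes n}=:Z_n.$$
Restrict the integral to configurations with one point in each interval, and apply Jensen's inequality:
$$\log Z_n\ge-n^2I(\rho)+\sum_iI(\rho_i)-\sum_i\int\log\frac{d\rho_i}{dm}\,d\rho_i.\tag{9}$$
On $[w]\in\mathcal P$ we have $d\rho_i/dm\le2^{|w|}$. So the last sum is at most $n\ell\log2$.

For any cylinder $[v]$, all but at most two of the numbers $\rho_i[v]$ are 0 or 1. Therefore $\sum_i\rho_i[v]^2\ge n\rho[v]-1/2$. Sum this over the nonempty prefixes $v$ of words in $\mathcal P$, including those words themselves. There are fewer than $2|\mathcal P|$ such prefixes, and their $\rho$-masses add up to $\ell$. Since $\eta_r$ is bounded, (6) gives $\sum_iI(\rho_i)\ge Ln\ell-Cn$.

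Insert these bounds and (8) into (9), using $I(\omega)=-\log\operatorname{cap}C_r$. We obtain
$$2\sum_{k<n}\log W_k\ge n(L-\log2)\log_2n-Cn,$$
which is the assertion. ∎

## 6. Independence of harmonic measures and Theorem 4(b)

Call a function on $\Sigma$ *even* if it is invariant under the reflection $\theta\mapsto(1-\theta_k)_k$.

**Proposition 9.** *If $f:\Sigma\to\mathbb R$ is even, locally constant and nonconstant, then $r\mapsto\int f\,d\omega_r$ is real analytic and nonconstant on $(0,1/2)$.*

**Proof of Theorem 4(b), assuming Proposition 9.** Exclude those $r$ for which $\int f\,d\omega_r\in\mathbb Z$ for some integer-valued $f$ as in the proposition. This excludes a countable set.

For a gap $j$ of the left half $[0]$, let $f_j$ be the indicator of the part of $C_r$ to its left, plus the reflection of that indicator. Then $\int f_j\,d\omega_r=2\omega_j$. A nontrivial integer combination of the $f_j$ is even and not identically zero, and it vanishes near the central gap. So it is nonconstant.

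For the remaining $r$, the harmonic measures of the gaps of $[0]$ are therefore independent. Theorem 3 gives the first assertion. The second follows because the almost periodic limit for a regular measure has density of states $\omega_r$, as in the proof of Corollary 2. ∎

We need two lemmas for the proposition.

**Lemma 10.** *If $\Phi(r,t)$ is holomorphic near $(0,0)$ and $\Phi(r,1/\log(1/r))=0$ for all small $r>0$, then $\Phi\equiv0$.*

*Proof.* Otherwise $\Phi=r^i(\Phi_i(t)+O(r))$ with $\Phi_i\not\equiv0$. For small $r$ and some $p$, we have $|\Phi_i(1/L)|\ge cL^{-p}$, which dominates $O(r)$. ∎

**Lemma 11.** *Let $c(\xi)$ depend on finitely many digits, and suppose that*
$$\Psi(r):=\iint c(\xi)\log\Big(1+\sum_{k\ge1}(\xi_k-\xi'_k)r^k\Big)\,dm(\xi)\,dm(\xi')=0$$
*for all small $r>0$. Then $c=0$.*

*Proof.* We continue $\Psi$ in $r$ up to its first possible singularity. Let $c$ take the value $c_w$ on the word $w\in\{0,1\}^n$, where $n\ge1$. On this word the argument of the logarithm is $d_w(r)+Y_r$, where
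$$d_w(r)=1-\frac r{1-r}+\sum_{k=1}^nw_kr^k,\qquad Y_r=\sum_{k>n}\xi_kr^k+\sum_{k\ge1}(1-\xi_k')r^k\ge0.$$
Write $\mathbf E$ for expectation over the digits, and put $F(r,d)=\mathbf E\log(d+Y_r)$. This is real analytic for $0<r<1$ and $d>0$, and
$$2^n\Psi(r)=\sum_wc_wF(r,d_w(r)).$$
Each $d_w$ is decreasing and has a simple zero $r_w\in[1/2,1)$. We have $r_w=1/2$ only for $w=0^n$.

Suppose $c\ne0$. Let $r_*=\min\{r_w:c_w\ne0\}$ and $\mathcal W=\{w:c_w\ne0,\ r_w=r_*\}$. By analytic continuation $\Psi=0$ on $(0,r_*)$. The terms outside $\mathcal W$ are analytic at $r_*$. Therefore
$$\sum_{w\in\mathcal W}c_wF(r,d_w(r))\quad\text{extends analytically across }r_*.\tag{10}$$

*Case 1: $r_*=1/2$.* Then $\mathcal W=\{0^n\}$. Put $Z=d_{0^n}(r)+Y_r$ for $r$ slightly below $1/2$. The first three $r$-derivatives of $Z$ are uniformly bounded. If $Z$ is small, the initial digits of $Y_r$ vanish, and so $\partial_rZ\le-1$. It follows that $\partial_r^3\log Z\le C-Z^{-3}$.

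The event $Y_{1/2}\le2^{1-k}$ has probability at least $4^{-k}$, so $\mathbf EY_{1/2}^{-3}=\infty$. By Fatou's lemma, $\partial_r^3\mathbf E\log Z\to-\infty$ as $r\uparrow1/2$. This contradicts (10).

*Case 2: $r_*>1/2$.* For $w\ne0^n$, the integer polynomial $(1-r)d_w(r)$ has leading coefficient $-1$. So $r_*$ is an algebraic integer, and $r_*^i\ne1/4$ for all integers $i\ge0$. Put $\kappa(r)=\log4/L$. Then $\kappa_*=\kappa(r_*)$ is not an integer.

Conditioning on the first digit of each sum in $Y_r$ gives
$$F(r,rd)-\tfrac14F(r,d)=\log r+\tfrac14\big[F(r,d+1)+F(r,d+r^n)+F(r,d+1+r^n)\big].$$
The right side is analytic near $(r_*,0)$; write it as $\sum_iA_i(r)d^i$. The function $A(r,d)=\sum_iA_i(r)d^i/(r^i-1/4)$ is also analytic there, since the denominators are uniformly bounded away from zero. The difference $F-A$ is multiplied by $1/4$ when $d$ is replaced by $rd$. So, for $r$ near $r_*$ and small $d>0$,
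$$F(r,d)=A(r,d)+d^{\kappa(r)}\,\Theta\Big(r,\frac{\log d}L\Big),$$
where $\Theta(r,y)$ is real analytic and 1-periodic in $y$.

Moreover $\Theta(r_*,\cdot)\not\equiv0$. Otherwise $\partial_dF(r_*,d)=\mathbf E(d+Y_{r_*})^{-1}$ would be analytic at $d=0$. By Stieltjes inversion this is impossible, since 0 is in the support of the law of $Y_{r_*}$.

Write $\delta=r_*-r$ and $d_w(r)=\delta\lambda_w(r)$ for $w\in\mathcal W$, with $\lambda_w$ positive and analytic near $r_*$. Define
$$U(r,y)=\sum_{w\in\mathcal W}c_w\lambda_w^{\kappa(r)}\,\Theta\Big(r,y+\frac{\log\lambda_w}L\Big).$$
By (10), the function $T(r)=\delta^{\kappa(r)}U(r,(\log\delta)/L)$ extends analytically across $r_*$.

We claim that $U\equiv0$. Otherwise $U=\delta^j(U_j(y)+O(\delta))$ uniformly in $y$, with $j\ge0$ an integer and $U_j$ periodic and not identically zero. Since $\delta^{\kappa(r)-\kappa_*}\to1$, the ratio $|T(r)|/\delta^{\kappa_*+j}$ then has a finite positive upper limit as $\delta\downarrow0$. This is impossible for an analytic $T$, because $\kappa_*+j$ is not an integer.

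Choose $l$ such that the $l$-th Fourier coefficient of $\Theta(r_*,\cdot)$ is nonzero, and put $\zeta=\log4+2\pi il$. Take the $l$-th Fourier coefficient of $U$ and multiply by $\delta^{\zeta/L}$. This gives
$$\sum_{w\in\mathcal W}c_w\,d_w(r)^{\zeta/L}=0$$
for $r$ slightly below $r_*$, and hence on all of $(0,r_*)$.

Since $d_w(0)=1$, Lemma 10 shows that $\sum_{\mathcal W}c_w\exp(\zeta t\log d_w(r))$ vanishes identically in $(r,t)$. For fixed small $r>0$ the numbers $d_w(r)$ are distinct. These exponentials in $t$ are therefore linearly independent, a contradiction. ∎

**Proof of Proposition 9.** We may assume $\int f\,dm=0$. Write $\omega_r=m+\nu_r$ with $\nu_r\in\mathcal H_0$. By Frostman's theorem and density, $I(\omega_r,\nu')=0$ for all $\nu'\in\mathcal H_0$.

Let the operator $K_r$ and the vector $k_r$ represent $B_r$ and $B_r(m,\cdot)$ on $\mathcal H_0$. By (6),
$$\nu_r=-t(1+tK_r)^{-1}k_r,\qquad t=1/L.$$
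The inverse exists by Lemma 8. This proves analyticity on $(0,1/2)$.

The right side is also holomorphic near $(0,0)$ as a function of two independent variables $(r,t)$, and it vanishes at $t=0$. Suppose $\int f\,d\omega_r$ is constant. Letting $r\to0$ shows that the constant is zero. Apply Lemma 10 and differentiate at $t=0$. This gives $k_r(f)=0$ for all small $r$.

Let $E_n$ be conditional expectation on the first $n$ digits, and put $f_1=\sum_{n\ge1}2^{n-1}(E_nf-E_{n-1}f)$. This function is nonzero, even, locally constant and of mean zero. For all $\nu\in\mathcal H$,
$$\langle\nu,f_1m\rangle=\nu\Big(\sum_{k\ge1}2^{-k}E_kf_1\Big)=\nu(f).$$
Thus $B_r(m,f_1m)=0$.

Let $u_r(\theta)$ be the $m$-average of $\eta_r(\theta,\theta')$ over $\{\theta_0'\ne\theta_0\}$. It is even. Put $(\mathcal Lf)(\theta)=\frac12(f(0\theta)+f(1\theta))$. Splitting according to the first digit at which $\theta$ and $\theta'$ differ gives
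$$0=B_r(m,f_1m)=\tfrac12\int f_2\,u_r\,dm,\qquad f_2=\sum_{n\ge0}2^{-n}\mathcal L^nf_1.$$
The sum is finite, so $f_2$ is even and locally constant. It is nonzero because $f_1=f_2-\frac12\mathcal Lf_2$.

By evenness, $\int_{[1]}f_2u_r\,dm=0$ for all small $r>0$, and $c(\xi)=f_2(1\xi)$ is nonzero. This contradicts Lemma 11. ∎
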